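# Fixation of planar $\mathcal U$-Ising dynamics: four stable directions suffice, three do not

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morris conjectured that, for every critical update family $\mathcal U$ on $\mathbb Z^2$, the $\mathcal U$-Ising dynamics fixates at $+$ when the initial density $p$ of plus spins is close to $1$. We prove the conjecture for every critical family with at least four stable directions, and disprove it in the remaining case. For every possible set of three stable directions, we construct a family in which all spins flip infinitely often for every $p\in(0,1)$. The positive result also covers the $\mathcal U$-voter dynamics and tolerates an arbitrarily strong bias towards $-$. It therefore answers a question of Damron, Petrov and Sivakoff on the nearest-neighbour coarsening model.

## 1. Introduction

### 1.1. Background

An *update family* $\mathcal U$ is a finite collection of finite nonempty subsets of $\mathbb Z^2\setminus\{0\}$, called *rules*. In a configuration $\sigma\in\{+,-\}^{\mathbb Z^2}$, a rule $X$ *opposes* the site $x$ if every spin in $x+X$ differs from $\sigma(x)$. In the *$\mathcal U$-Ising dynamics*, $x$ flips at rate $1$ whenever some rule opposes it. In the *$\mathcal U$-voter dynamics*, its flip rate is the fraction of rules that oppose it.

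The initial spins are independent, equal to $+$ with probability $p=1-q$. The system *fixates at $+$* if every spin is eventually $+$. We write $p_c(\mathcal U)$ for the infimum of those $p$ for which the $\mathcal U$-Ising dynamics almost surely does so.

A direction $u\in S^1$ is *stable* if no rule is contained in $\mathbb H_u=\{x:\langle x,u\rangle<0\}$. The set $\mathcal S$ of stable directions is a finite union of closed arcs, possibly single points, with rational endpoints [4]. The family is *supercritical* if some open semicircle misses $\mathcal S$. It is *critical* if it is not supercritical and some semicircle contains only finitely many stable directions. A critical family has $|\mathcal S|\ge3$.

**Conjecture** (Morris [14]; see [3, Conjecture 1.3]). *Every critical family satisfies $p_c(\mathcal U)<1$.*

Fontes, Schonmann and Sidoravicius [9] proved this for zero-temperature Glauber dynamics, whose rules are the pairs of nearest neighbours of the origin. Blanquicett [3] extended their argument to critical families whose minus droplets disappear in polynomial time. He conjectured that all critical families have this property, and verified its analogue for a class of $\mathcal U$-voter dynamics. Marêché [13] proved fixation in the presence of a positive density of frozen plus spins. To our knowledge these are the strongest previous results on the conjecture.

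Damron, Petrov and Sivakoff [8] studied zero-temperature Glauber dynamics on $\mathbb Z^d$ with ties resolved to $+$ with probability $\theta$. Let $\theta_c(p,d)$ be the infimum of those $\theta$ that give almost sure fixation at $+$. They proved that $\theta_c(p,d)<1$, and asked whether $1/2<\theta_c(p,d)<1$ for some $p\in(0,1)$ and $d\ge2$ [8, Question 1].

A related precedent is Chen's work on the symmetric nearest-neighbour contact process with sexual reproduction. Its empty state is stable under a small initial density on $\mathbb Z^2$ [5], but can be unstable in higher dimensions [6].

### 1.2. Results

For $\delta\in(0,1]$, a *$(\mathcal U,\delta)$-dynamics* is a finite-range spin system with flip rates at most $1$ such that:

- a plus spin can flip only if some rule opposes it;
- a minus spin flips at rate at least $\delta$ if some rule opposes it.

The $\mathcal U$-Ising and $\mathcal U$-voter dynamics are examples, with $\delta=1$ and $\delta=1/|\mathcal U|$.

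**Theorem 1.** *Suppose that $\mathcal U$ is not supercritical, $|\mathcal S|\ge4$ and $\mathcal S\ne S^1$. For every $\delta\in(0,1]$ there are $c,q_0>0$ such that, if $0<q\le q_0$, every $(\mathcal U,\delta)$-dynamics almost surely fixates at $+$, and*
$$\mathbb P\big(\sigma_s(0)=-\text{ for some }s\ge t\big)\le t^{-c\log(1/q)}$$
*for all large $t$. If $\mathcal U$ is critical and $\mathcal S$ is infinite, the bound improves to $e^{-c\sqrt t}$.*

**Theorem 2.** *Let $\mathcal S$ be any set of three rational directions meeting every open semicircle. There is a critical family with stable set $\mathcal S$ whose $\mathcal U$-Ising dynamics has the following property. For every $p\in(0,1)$, almost surely every spin flips infinitely often, and*
$$\liminf_{t\to\infty}\mathbb P(\sigma_t(0)=-)\ge 1/30.$$
*In particular, $p_c(\mathcal U)=1$.*

Thus Morris's conjecture holds for all critical families with a given stable set $\mathcal S$ if and only if $|\mathcal S|\ge4$. Combined with [3, Theorem 1.9], Theorem 2 also disproves Blanquicett's polynomial erosion conjecture [3, Conjecture 1.8].

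It was further conjectured that the transition occurs at $p=1/2$ (see [3, §1.1]). This fails for every critical stable set.

**Theorem 3.** *If $\mathcal S$ is the stable set of a critical family and $p_0<1$, then some family with stable set $\mathcal S$ has $p_c(\mathcal U)\ge p_0$.*

Finally, the question of [8] has a positive answer.

**Corollary 4.** *As $p\to0$, $\theta_c(p,2)\to1$. In particular, $1/2<\theta_c(p,2)<1$ for all small $p>0$.*

*Proof.* Fix $\theta_0<1$ and exchange the signs. For every $\theta\le\theta_0$ the model becomes a $(\mathcal U,1-\theta_0)$-dynamics for the nearest-neighbour family, which has four stable directions. By Theorem 1, the original model fixates at $-$ for all $\theta\le\theta_0$ once $p$ is small enough. The bound $\theta_c<1$ is from [8]. ∎

We do not settle whether $p_c=1/2$ for nearest-neighbour Glauber dynamics, nor the general $\mathcal U$-voter case with three stable directions.

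### 1.3. Why three and four differ

The following heuristic guides the proofs. A minus droplet of size $\ell$ is created with probability about $e^{-\lambda\ell}$, where $\lambda$ is large when $q$ is small. It may live for a time exponential in $\ell$, which is too long for the method of [3, 9]. During that time a larger droplet can absorb it at exponentially many positions.

If droplets are triangles, a small triangle whose vertex touches a side of a large one contributes its entire size. The choice of position then lowers $\lambda$ by a constant on passing from scale $\ell$ to scale $e^{c\ell}$. After finitely many such steps the cost is gone.

With four or more stable directions, absorbing a long-lived droplet away from a corner wastes perimeter. This waste pays for the choice of position.

## 2. Proof of Theorem 1

In this section, $c$ and $C$ denote positive constants that depend only on $\mathcal U$ and $\delta$ and may change from line to line. Let $R$ be an integer bounding the Euclidean norms of all elements of rules.

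### 2.1. A comparison process

Give each site independent Poisson processes of *birth marks*, of rate $1$, and *death marks*, of rate $\delta$. For $A\subset\mathbb Z^2$, define the occupied set $\xi_t^A$, with $\xi^A_0=A$, as follows.

- At a birth mark, $x$ becomes occupied if $x+X$ is entirely occupied for some rule $X$.
- At a death mark, $x$ becomes vacant if $x+X$ is entirely vacant for some rule $X$.

This construction is increasing in $A$. By the basic coupling [11, Chapter III], the minus set of any $(\mathcal U,\delta)$-dynamics stays inside $\xi^A_t$, where $A$ is the initial minus set. It suffices to study $\xi$.

The definition of stability gives the following fact.

**(S)** If $u\in\mathcal S$, a birth at $x$ requires an occupied site $y$ with $|y-x|\le R$ and $\langle y,u\rangle\ge\langle x,u\rangle$.

### 2.2. Perimeter and thickness

There are three cases.

- **Case I:** $\mathcal S$ is finite.
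- **Case II:** $\mathcal S$ contains an open arc whose opposite arc misses $\mathcal S$.
- **Case III:** neither holds. Then the interior of $\mathcal S$ is nonempty and symmetric, so $\mathcal U$ is not critical.

By compactness, we can choose a finite set $\mathcal T\subset\mathcal S$ of rational directions meeting every open semicircle. In Case I take $\mathcal T=\mathcal S$. In Case III include three opposite pairs and a boundary point $u_*$ of $\mathcal S$.

Call $u\in\mathcal T$ *erodible* if $-u\notin\operatorname{int}\mathcal S$. In Case I every $u\in\mathcal T$ is erodible, and in Case III $u_*$ is erodible.

Choose $\alpha_u>0$ with $\sum_{u\in\mathcal T}\alpha_uu=0$. For finite nonempty $F\subset\mathbb Z^2$, put
$$h_F(u)=\max_{x\in F}\langle x,u\rangle,\qquad \phi(F)=\sum_{u\in\mathcal T}\alpha_uh_F(u),$$
$$D(F)=\{x\in\mathbb R^2:\langle x,u\rangle\le h_F(u)\text{ for all }u\in\mathcal T\}.$$
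For $z\in D(F)$ we have $\phi(F)=\sum_u\alpha_u(h_F(u)-\langle z,u\rangle)$, a sum of nonnegative terms. Hence $\phi(F)\ge0$ and $\operatorname{diam}D(F)\le C\phi(F)$.

The *side $u$* of $D(F)$ is its intersection with the line $\langle x,u\rangle=h_F(u)$. It may be a single point. Define the *thickness* $f(F)$ to be the length of the shortest side in Case I, $0$ in Case II, and $\phi(F)$ in Case III.

**Lemma 5.**

(a) $f(F\cup F')\ge\min\{f(F),f(F')\}$.

(b) $f(F)\le C\phi(F)$ *and* $|f(F)-f(F')|\le C\max_{u\in\mathcal T}|h_F(u)-h_{F'}(u)|$.

(c) *If $z\in F$, $u_0\in\mathcal T$, and $h_F(u)-\langle z,u\rangle\le k$ for all $u\in\mathcal T\setminus\{\pm u_0\}$, then $f(F)\le Ck$.*

*Proof.* Case II is trivial. In Case III, (a) and (b) are immediate, and (c) holds because two opposite pairs remain after removing $\pm u_0$.

In Case I, let $u_-,u_+$ be the neighbours of $u$ in the cyclic order of $\mathcal T$, at angles $\theta_-,\theta_+\in(0,\pi)$ from $u$. Side $u$ has length
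$$\frac{h_F(u_-)}{\sin\theta_-}+\frac{h_F(u_+)}{\sin\theta_+}-(\cot\theta_-+\cot\theta_+)\,h_F(u).\tag{1}$$
This gives (b). If $h_F(u)\ge h_{F'}(u)$, it also shows that side $u$ of $D(F\cup F')$ is at least as long as that of $D(F)$. This gives (a).

For (c), translate $z$ to the origin, so that $h_F\ge0$. If $-u_0\notin\mathcal T$, then since $|\mathcal T|\ge4$, three consecutive directions have $h_F\le k$, and (1) applies. If $-u_0\in\mathcal T$, the four angles adjacent to $\pm u_0$ sum to at most $2\pi$. So for one choice of $u=\pm u_0$ we have $\theta_-+\theta_+\le\pi$, that is, $\cot\theta_-+\cot\theta_+\ge0$. For this $u$, (1) is at most $Ck$. ∎

### 2.3. Blocks

Let $B$ be a set of $n$ sites. We define a partition of $B$ into *blocks* that coarsens with time. Start with singletons. Whenever two blocks $P,P'$ satisfy $\operatorname{dist}(\xi_t^P,\xi_t^{P'})\le2R$, replace them by their union. Simultaneous merges, including those at time $0$, are performed one at a time.

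A block is *living* while $\xi_t^P\neq\emptyset$, and its thickness is then $f(\xi_t^P)$. A dead block never merges.

A ball of radius $R$ meets the occupied set of at most one block. By induction over the marks, for every union $U$ of current blocks,
$$\xi_t^U=\bigcup_{P\subset U}\xi_t^P,$$
and the partition process started from $U$ has so far been the restriction of the one started from $B$. Say that $B$ *coalesces* if it eventually forms a single block. In particular, each current block coalesces when run on its own.

At a merge $e$, occurring at time $t_e$, name the two blocks $P_e,P'_e$ so that $|P_e|\le|P_e'|$. We call them the *light* and the *heavy* block. Let $F_e,F_e'$ be their occupied sets, and choose $z_e\in F_e$ within distance $2R$ of $F_e'$. Define the nonnegative quantities
$$g_e(u)=h_{F_e}(u)-\langle z_e,u\rangle,\qquad g_e'(u)=h_{F_e'}(u)-\langle z_e,u\rangle+2R,$$
$$\omega_e=\sum_{u\in\mathcal T}\alpha_u\min\{g_e(u),g'_e(u)\}.$$
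Since $\max\{g,g'\}=g+g'-\min\{g,g'\}$,
$$\phi(F_e\cup F_e')\le\phi(F_e)+\phi(F_e')+C-\omega_e.$$

By (S), each $h_{\xi_t^P}(u)$, $u\in\mathcal T$, is nonincreasing in $t$. We call a decrease of $\phi(\xi^P_t)$ for a current block $P$ an *erosion*. Each erosion has size at least $c$, because the directions in $\mathcal T$ are rational. The sum of $\phi$ over living blocks starts at zero and stays nonnegative, and there are fewer than $n$ merges. Therefore
$$\sum_e\omega_e+(\text{total size of all erosions})\le Cn.\tag{2}$$

We always have $\xi_t^P\subset D(P)$. So $z_e$ lies in $D(P_e)$ and within distance $2R$ of $D(P'_e)$, and the same computation gives $\phi(P_e\cup P_e')\le\phi(P_e)+\phi(P_e')+C$. Hence every block satisfies
$$\xi_t^P\subset D(P),\qquad\phi(P)\le C|P|,\qquad \operatorname{diam}D(P)\le C|P|.\tag{3}$$

If two distinct light blocks intersect, one contains the other and has at least twice its size. So at most $n2^{-j}$ light blocks have size in $[2^j,2^{j+1})$, and
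$$\sum_e\log(1+|P_e|)\le Cn.\tag{4}$$

**Lemma 6.** *For $k\ge1$ and $t\ge0$, the probability that at every time in $[t,2t]$ some living block has thickness at most $k$ is at most $\exp(Cn^2-te^{-Ck})$. In Case II, moreover, $\mathbb P(\xi_t^B\ne\emptyset)\le\exp(Cn^2-ct)$.*

*Proof.* In Case II, choose an irrational $v\in\mathcal S$ with $-v\notin\mathcal S$. The unique occupied site maximising $\langle\cdot,v\rangle$ dies at rate $\delta$, and by (S) is never occupied again. By (3), at most $Cn^2$ sites are ever occupied. So the extinction time is dominated by a sum of $Cn^2$ independent exponential variables of rate $\delta$. This gives both claims.

In Cases I and III, suppose that at some time a living block $P$ has thickness at most $k$. Then the polygon $D$ of its occupied set has a side $u$, with $u$ erodible, containing $j\le Ck$ lattice points.

There is a sequence of unstable directions converging to $-u$ from one side, and a single rule $X$ witnesses infinitely many of them. So for a suitable unit normal $u^\perp$, every $y\in X$ satisfies either $\langle y,u\rangle>0$, or $\langle y,u\rangle=0$ and $\langle y,u^\perp\rangle>0$.

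List the lattice points of the side as $x_1,\dots,x_j$, in decreasing order of $\langle\cdot,u^\perp\rangle$. With probability at least $e^{-Ck}$, the following holds for every $i\le j$: in the $i$-th subsequent unit time interval, $x_i$ has a death mark, and no $x_l$ with $i-R\le l\le i$ has a birth mark.

On this event, by induction, $x_1,\dots,x_i$ are vacant in $\xi^P$ after $i$ intervals. Indeed, (S) prevents births at the $x_l$ with $l<i-R$, and $x_i+X$ is vacant at the death mark. So within time $Ck$ the block merges, erodes or dies.

By (2), there are at most $Cn$ merges, erosions and deaths of blocks in total. Divide $[t,2t]$ into $N=\lfloor t/(Ck)\rfloor$ intervals. By the Markov property, the probability in question is at most
$$\mathbb P\big(\mathrm{Bin}(N,e^{-Ck})\le Cn\big)\le\exp\big(Cn-Ne^{-Ck}/2\big).$$
Increasing $C$ gives the claim. ∎

### 2.4. Counting coalescing sets

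**Proposition 7.** *For every $n\geq1$,*
$$\sum_{B\ni0,\ |B|=n}\mathbb P(B\text{ coalesces})\le C^n.$$

*Proof.* For an integer $s\ge0$, the *$s$-components* of $B$ are the components of the graph joining points of $B$ at distance at most $2^s$. Let $N_s$ be their number, and put
$$\Lambda(B)=\sum_{s\ge0}(N_s-1).$$
A Euclidean minimum spanning tree of $B$ has exactly $N_s-1$ edges longer than $2^s$. Thus $\Lambda(B)$ is the sum of $\lceil\log_2|x-y|\rceil$ over its edges $xy$. There are at most $4^n$ rooted plane trees on $n$ vertices, so
$$\sum_{B\ni0,\ |B|=n}8^{-\Lambda(B)}\le4^n\Big(\sum_{x\in\mathbb Z^2\setminus\{0\}}|x|^{-3}\Big)^{n-1}\le C^n.$$
It therefore suffices to prove, for each fixed $B$ with $n$ sites, that
$$\mathbb P(B\text{ coalesces})\le C^n8^{-\Lambda(B)}.\tag{5}$$

**Step 1: regular components.** Fix a small constant $\gamma>0$ and then a large constant $s_0$. Call $(s,Q)$ a *small pair* if $s\ge s_0$ and $Q\ne B$ is an $s$-component with $|Q|\le s^2$. Write $r=2^s$. By (3), $\xi^Q$ stays within distance $Cs^2\le r/8$ of $Q$.

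A *birth path* is a sequence of sites $x_0,\dots,x_j$, with steps of length at most $R$, together with birth marks at $x_1,\dots,x_j$ at increasing times. A small pair is *regular* if the following hold.

1. No birth path in the time interval $[0,2\sqrt r]$ leads from distance more than $r/2$ from $Q$ to distance at most $r/4$ from $Q$.
2. In the process started from $Q$, there is a time in $[\sqrt r,2\sqrt r]$ at which every living block has thickness greater than $\gamma s$.
3. The process $\xi^Q$ is empty at time $e^{s^3}$.

With $j=\lceil r/(4R)\rceil$, condition 1 fails with probability at most $Cs^2r^2(C\sqrt r)^j/j!\le e^{-cr}$. By Lemma 6, condition 2 fails with probability at most $\exp(Cs^4-r^{3/8})$ if $\gamma$ is small. All blocks of the process from $Q$ have thickness at most $Cs^2$, so Lemma 6 bounds the failure probability of condition 3 by $\exp(Cs^4-e^{s^3-Cs^2}/2)$. Altogether, a small pair is irregular with probability at most $\exp(-2^{s/4})$.

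Regularity depends only on the marks within distance $r/2$ of $Q$. (For condition 1, consider the final portion of the path.) For fixed $s$ these regions are disjoint, so the events are independent.

Let $I_s$ be the number of irregular small pairs at scale $s$, and let $I=\sum_sI_s$. Since $\sum_{s\ge s_0}s^{-2}\le1$, Hölder's inequality gives
$$\mathbb E\,8^I\le\prod_{s\ge s_0}\big(\mathbb E\,8^{s^2I_s}\big)^{1/s^2}\le\prod_{s\ge s_0}\big(1+8^{s^2}e^{-2^{s/4}}\big)^{n/s^2}\le2^n.$$

Now $\Lambda(B)$ is at most the number of pairs $(s,Q)$ in which $Q\ne B$ is an $s$-component. At most $s_0n+\sum_{s\ge s_0}n/s^2\le Cn$ of these are not small. We shall prove the deterministic statement
$$\text{if }B\text{ coalesces, there are at most }Cn\text{ regular pairs.}\tag{6}$$
Coalescence then implies $I\ge\Lambda(B)-Cn$, and (5) follows from Markov's inequality.

**Step 2: assigning regular pairs to merges.** Suppose that $B$ coalesces. Assign a regular pair $(s,Q)$ to the first merge $e$ between a block inside $Q$ and a block disjoint from $Q$.

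The latter block lies at distance more than $r$ from $Q$, yet at time $t_e$ it occupies a site within distance $r/8+2R\le r/4$ of $Q$. By (3) it has at least $cr>s^2$ elements, so it is the heavy block. Each site it occupies is the end of a birth path starting in it. Using conditions 1 and 3, we obtain
$$\begin{gathered}P_e\subset Q,\qquad |P_e|\le s^2,\qquad |P_e'|\ge c2^s,\\ \operatorname{dist}(P_e,P_e')>2^s,\qquad 2\cdot2^{s/2}<t_e<e^{s^3}.\end{gathered}\tag{7}$$

Call a merge $e$ *charged* if some pair is assigned to it, and let $s_e$ be the largest scale of such a pair. Since $e$ and $s$ determine $Q$, at most $s_e$ pairs are assigned to $e$. It suffices to show that the sum of $s_e$ over charged merges is at most $Cn$.

For a merge $e$, consider the directions $u\in\mathcal T$ with $g_e'(u)\le g_e(u)$. There are two possibilities.

- They all lie in some set $\{\pm u_0\}$. Then $g_e(u)\le C\omega_e$ in all other directions, so $f(F_e)\le C\omega_e$ by Lemma 5(c). Call $e$ a *side merge*.
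- They include two linearly independent directions $u,u'$. Then $z_e$ is within distance $C(1+\omega_e)$ of the point $x$ defined by $\langle x,u\rangle=h_{F_e'}(u)$ and $\langle x,u'\rangle=h_{F_e'}(u')$. Fix one such pair, and call $e$ a *corner merge of type $\{u,u'\}$*.

**Step 3: side merges.** For a charged merge $e$, let $\tau_e<t_e$ be a time given by condition 2 for the pair at scale $s_e$. Let $\Delta_e$ be the total erosion during $(\tau_e,t_e]$ of blocks contained in $P_e$.

At time $\tau_e$ all these blocks are living, since they later merge. So they all have thickness greater than $\gamma s_e$. By Lemma 5(a,b), their minimum thickness does not decrease at a merge, and decreases by at most $Ca$ at an erosion of size $a$. Thus
$$f(F_e)\ge\gamma s_e-C\Delta_e.$$

No erosion is counted in both $\Delta_e$ and $\Delta_{e'}$ for distinct charged merges $e,e'$. Otherwise $P_e$ and $P_{e'}$ intersect, so, say, $P_e\cup P_e'\subset P_{e'}$. Then (7) gives $s_{e'}^2\ge c2^{s_e}$. Since $s_0$ is large,
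$$\tau_{e'}\ge2^{s_{e'}/2}>\exp(s_e^3)>t_e,$$
so the two time intervals are disjoint, a contradiction.

By (2), the sum of $s_e$ over charged side merges is therefore at most $C\sum_e(\omega_e+\Delta_e)\le Cn$.

**Step 4: corner merges.** We use the heavy-path decomposition of the merge tree. Start from a singleton and follow it through successive merges for as long as its block is the heavy one. Call the resulting sequence of blocks and merges a *lineage*. Each merge belongs to exactly one lineage. The last block of a lineage is either $B$ or a light block, and different lineages have different last blocks.

Fix a type and a lineage, with merges $e_1,e_2,\dots$ and last block $P$. By (7), its first charged corner merge $e$ of that type satisfies $s_e\le C\log(1+|P|)$. By (4), these first merges contribute at most $Cn$ in total.

Now let $e_i,e_j$, with $i<j$, be consecutive charged corner merges of that type in the lineage. Let $\Delta_{ij}$ be the erosion of the blocks of the lineage between them. By (3), the merge $e_l$ increases each value $h(u)$ of the lineage's occupied set by at most $C|P_{e_l}|$. Also, $z_e$ is within distance $C|P_e|$ of $P_e$. Since $P_{e_i}\subset P'_{e_j}$, (7) gives
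$$2^{s_{e_j}}<\operatorname{dist}(P_{e_i},P_{e_j})\le C\Big(\omega_{e_i}+\omega_{e_j}+\Delta_{ij}+\sum_{l=i}^j|P_{e_l}|\Big).$$
Take logarithms, and use $\log(1+\sum a_l)\le\sum\log(1+a_l)$ and $\log(1+a)\le a$. We get
$$s_{e_j}\le C\Big(\omega_{e_i}+\omega_{e_j}+\Delta_{ij}+\sum_{l=i}^j\log(1+|P_{e_l}|)\Big).$$
When we sum over consecutive pairs and over lineages, each term is counted at most twice per type. By (2) and (4), the total is at most $Cn$. This proves (6), and hence the proposition. ∎

### 2.5. Conclusion

Let $A$ be the initial minus set, and suppose that $0\in\xi^A_s$ for some $s\ge t$. By finite speed of propagation, the same holds for some finite subset of $A$. Let $B$ be the block of this subset that occupies $0$ at time $s$. Then $B\subset A$ coalesces, lies within distance $C|B|$ of $0$, and has $\xi^B_t\ne\emptyset$. Hence
$$\mathbb P(0\in\xi_s^A\text{ for some }s\ge t)\le\sum_{n\ge1}q^n\sum_{\substack{|B|=n\\B\subset[-Cn,Cn]^2}}\mathbb P(B\text{ coalesces},\ \xi_t^B\ne\emptyset).$$

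Let $a>0$ be a small constant. By Proposition 7, the terms with $n>a\log t$ sum to at most $\sum_{n>a\log t}(Cq)^n$. For small $q$, this is at most $t^{-(a/2)\log(1/q)}$.

For each $n\le a\log t$ there are at most $(Cn)^{2n}$ sets $B$. By Lemma 6 with $k=Cn$, each survives to time $t$ with probability at most $\exp(Cn^2-te^{-Cn}/2)$. For small $a$ and large $t$, these terms sum to at most $e^{-\sqrt t}$. This proves the first bound. It holds at every site, so fixation follows.

A critical family with infinite $\mathcal S$ falls in Case II. There we split the sum at $n=a\sqrt t$ and use the last assertion of Lemma 6, which gives the bound $e^{-c\sqrt t}$. ∎

## 3. An automaton that survives from every density

Identify $\mathbb Z^2$ with
$$\mathbb L=\{x\in\mathbb Z^3:x_1+x_2+x_3=0\}$$
through the first two coordinates, and put $\|x\|=\max_j|x_j|=\frac12\sum_j|x_j|$. For $a\in\mathbb Z^3$, the *triangle*
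$$T(a)=\{x\in\mathbb L:x_j\le a_j\text{ for }j=1,2,3\}$$
has *size* $a_1+a_2+a_3$. It is empty if its size is negative. Otherwise its diameter equals its size.

With $\mathbf e_1,\mathbf e_2,\mathbf e_3$ the standard basis, let
$$V_j(z)=\{z+\mathbf e_j-\mathbf e_k:k\ne j\},\qquad \Phi(A)=A\cup\{z:V_j(z)\subset A\text{ for some }j\}.$$
Thus $\Phi$ completes every triangle of size $1$ that has two occupied points. Every triangle $T$ satisfies $\Phi(T)=T$.

Declare each point $(z,n)\in\mathbb L\times\{1,2,\dots\}$ to be an *error*, independently with probability $\varepsilon$. Define
$$\eta_0^A=A,\qquad\eta_n^A=\Phi(\eta^A_{n-1})\setminus\{z:(z,n)\text{ is an error}\}.$$
All times in this section are integers.

**Proposition 8.** *There is $\varepsilon>0$ with the following property. If $A$ is a Bernoulli set of any density $\rho>0$, then almost surely $0\in\eta^A_n$ for infinitely many $n$, and $\liminf_n\mathbb P(0\in\eta^A_n)\ge1/2$.*

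### 3.1. Merging two triangles

Say that a set $A$ *fills* a triangle $T$ of size $L$ if
$$\mathbb P(\eta_s^{A\cap T}\ne\eta_s^T)\le e^{-s}\quad\text{for all integers }s\in[\log L,L].$$
This is a deterministic, increasing property of $A$.

**Lemma 9.** *There are $\varepsilon>0$ and $\ell_0$ such that the following holds for $\ell\ge\ell_0$. Let $T=T(a)$ and $T'=T(b)$, where $b_1\le a_1$, $b_2\le a_2$ and $b_3\ge a_3$. Suppose that $T'$ has size $\ell$, that $T$ has size in $[\ell,e^\ell]$, and that $T\cap T'$ has size $w=b_1+b_2+a_3\ge\sqrt\ell$. Let $L$ be the size of $T^*=T(a_1,a_2,b_3)$.*

*If $A\subset T^*$ fills both $T$ and $T'$, then for all $t\in[L^3,e^L]$ and $z\in T^*$,*
$$\mathbb P(\eta_t^A\text{ fills }T^*)\ge1-3e^{-w}-L^{-5},\qquad\mathbb P(z\in\eta_t^A)\ge1/2.$$

The case $T=T'$ says that a filled triangle persists for an exponentially long time. The proof adapts Toom's argument [15], in the form given by Berman and Simon [2] and Gács [10], to a growing domain with boundary.

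*Proof.* **Step 1: a growing domain.** We enlarge $T\cup T'$ to $T^*$ one site at a time. Suppose that the current domain is $T\cup T(b')$, where initially $b'=b$.

If $b'_1<a_1$, add the sites with $z_1=b_1'+1$ and $a_3<z_3\le b_3$, in increasing order of $z_3$. Each such $z$ has $z_2<b_2'$. So $z+\mathbf e_2-\mathbf e_1\in T(b')$, while $z+\mathbf e_2-\mathbf e_3$ either lies in $T$ or is the previously added site. Hence $V_2(z)$ is already in the domain when $z$ is added. When the row is complete, increase $b_1'$ by one. Once $b_1'=a_1$, do the same with indices $1$ and $2$ exchanged.

Let $\Omega_n=T\cup T'$ for $n\le\ell$, and then add one site at each of the times $\ell+8,\ell+16,\dots$. The site added at time $n$ is called *new* at that time. There are at most $L$ rows of at most $\ell$ sites each, so $\Omega_n=T^*$ for $n\ge L^3$.

Call $n$ *late* if $n\ge\ell$ and $\Omega_n=T^*$. Put $\kappa(n)=(a_1,a_2,b_3)$ for late $n$, and otherwise $\kappa(n)=(b_1',b_2',a_3)$ with the current $b'$. Considering separately the sites of $T$, of $T(b')$ and of the unfinished row, we see that
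$$z\in\Omega_n,\ z_j<\kappa_j(n)\quad\Longrightarrow\quad V_j(z)\subset\Omega_n.\tag{8}$$
Let $w_n=\sum_j\kappa_j(n)\ge w$. It equals $L$ at late times, and takes each value at most $9\ell$ times before that.

For $n\le\ell$, let $H_n=(T\setminus\eta_n^T)\cup(T'\setminus\eta_n^{T'})$. Let $(\chi_n)_{n\ge\ell}$ be the automaton started at time $\ell$ from $\Omega_\ell\setminus H_\ell$, and put $H_n=\Omega_n\setminus\chi_n$ for $n>\ell$. Since $A$ fills $T$ and $T'$,
$$\mathbb P(\chi_n\subset\eta_n^A\text{ for all }n\ge\ell)\ge1-2e^{-\ell}.\tag{9}$$

Call $(z,n)$ a *hole* if $z\in H_n$. There are none at time $0$. If a hole $(z,n)$ is not an error, its *parents* are all holes $(y,n-1)$ with $\|y-z\|\le1$. Errors have no parents. For each $j$, a hole $(z,n)$ that is not an error has a parent $(y,n-1)$ with
$$y_j-z_j\ge\begin{cases}-1&\text{if $z$ is new at time $n$},\\ 0&\text{if $z$ is not new},\\ 1&\text{if $z$ is not new and }z_j<\kappa_j(n-1).\end{cases}\tag{10}$$
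For $n>\ell$, this follows from $z\notin\Phi(\chi_{n-1})$, the construction of the rows, and (8). For $n\le\ell$, apply the same reasoning to $\eta^T$ or $\eta^{T'}$ in its own triangle.

**Step 2: explanation trees.** Two holes at time $n$ are in the same *class* if they are joined by an undirected path of parent edges using only times at most $n$. A class containing an error is a singleton. A class at time $n$ is *dangerous* if, for each $j$, it contains a hole $(z,n)$ with $z_j\ge\kappa_j(n-1)$. Let $\zeta$ be the first time at which there is a dangerous class.

A *node* is a class with four chosen holes $v^0,\dots,v^3$, not necessarily distinct, called its *poles*. Its *span* is $v^1_1+v^2_2+v^3_3$, where subscripts denote spatial coordinates. Fix a root node at a time at most $\zeta$, with span $S\ge0$. We build a tree of nodes whose leaves are errors.

Consider a node that is not an error. Choose parents $y^j$ of its poles $v^j$, using (10) for $j=1,2,3$. The choice of $y^0$ is free. The node's *gain* is $\sum_{j=1}^3(y_j^j-v_j^j)$.

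Consider the classes one time step earlier that contain parents of holes in this node's class. Join two of them if they contain parents of a common hole, and call that pair of parents a *fork*. The two ends of a fork are at distance at most $2$. This graph of classes is connected, as one sees by cutting paths of parent edges at their visits to the node's time.

Take a spanning tree of this graph, with one fork per edge, and keep the smallest subtree containing the classes of $y^0,\dots,y^3$. Its classes are the node's *children*. The $j$-th pole of a child is $y^j$ if the child contains $y^j$. Otherwise it is the child's end of the first fork on the way to $y^j$. By minimality, both ends of every kept fork are poles.

For fixed $j$, the $j$-th poles of the children consist of $y^j$ and exactly one end of each kept fork. A fork with ends $x,x'$ satisfies $\sum_j\min\{x_j,x_j'\}=-\|x-x'\|\ge-2$. So a node with $d$ children satisfies
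$$\text{sum of the children's spans}\ \ge\ \text{span}+\text{gain}-2(d-1).\tag{11}$$

Continue until all leaves are errors. Distinct classes cannot share a child, so all nodes are distinct classes. Let there be $m$ leaves and $N$ internal nodes.

By (10), every gain is at least $-3$. An internal node other than the root is not dangerous, so its gain is at least $1$ unless it contains a new site. The times of the internal nodes form an interval of at most $N$ integers, so at most $N/8+1$ of these nodes contain a new site. The total gain is thus at least $N-4(N/8+2)=N/2-8$. Leaves have span $0$, so summing (11) gives
$$S+N/2\le2m+6\le8m.$$

Call two space-time points adjacent if they differ by at most $2$ in space and at most $1$ in time. By induction from the leaves, the set of all poles is connected. It has at most $4N+m\le65m$ points.

For $k\ge1$, let $W(v,k)$ be the event that, for some integer $m\ge k/16$, the point $v$ lies in a connected set of at most $65m$ points containing at least $m$ errors. There are at most $C^m$ choices of such a set together with $m$ of its points, where $C$ is absolute. So we can fix $\varepsilon$ small enough that
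$$\mathbb P(W(v,k))\le\sum_{m\ge k/16}(C\varepsilon)^m\le e^{-10k}\qquad\text{for all }k\ge1.$$

For holes at times at most $\zeta$, the construction shows the following.

- **(A)** If $v$ is a pole of a node with span $k\ge1$, then $W(v,k)$ occurs.
- **(B)** For every hole $v$, the event $W(v,1)$ occurs. If $v$ starts a chain of $k$ successive parents, then $W(v,k)$ occurs.

For (B), take all four poles equal to $v$ and choose $y^0$ along the chain, so that $N\ge k$.

**Step 3: dangerous classes are unlikely.** Fix $o\in T\cap T'$, so that $o_j\le\kappa_j(n)$ for all $j$ and $n$. Suppose that $\zeta=n$. In a dangerous class, choose $v^j$ to maximise the $j$-th coordinate for $j=1,2,3$, and put $v^0=v^1$. The span $k$ is at least $w_{n-1}$. The triangle $T(v^1_1,v^2_2,v^3_3)$ has size $k$ and contains both $o$ and the sites of the class. So $v^1$ is within distance $k$ of $o$, and (A) gives
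$$\mathbb P(\zeta=n)\le\sum_{k\ge w_{n-1}}7k^2e^{-10k}\le e^{-5w_{n-1}}.\tag{12}$$
Since $\sqrt\ell\le w\le L$ and $t\le e^L$, for large $\ell_0$ we get
$$\mathbb P(\zeta\le t)\le10\ell e^{-5w}+te^{-5L}\le e^{-w}.\tag{13}$$
Together with (9) and (B), this gives $\mathbb P(z\notin\eta_t^A)\le2e^{-\ell}+e^{-w}+e^{-10}\le1/2$.

**Step 4: filling.** Let $\chi'$ be the automaton started from $T^*$ at time $t$, so that $\chi_n\subset\chi_n'$ for $n\geq t$. If $n>t$ and $x\in\chi_n'\setminus\chi_n$, then $(x,n)$ is a hole, is not an error, and has a parent in $\chi'_{n-1}\setminus\chi_{n-1}$. So a disagreement at time $t+s$ starts a chain of $s$ parents. By (12) and (B), for $1\le s\le L$,
$$\mathbb P(\zeta>t,\ \chi_{t+s}\ne\chi'_{t+s})\le Le^{-5L}+(L+1)^2e^{-10s}.$$
The event $\{\zeta>t\}$ is determined by time $t$. Conditioning at that time and applying Markov's inequality,
$$\mathbb P(\zeta>t,\ \chi_t\text{ does not fill }T^*)\le\sum_{\log L\le s\le L}e^s\big(Le^{-5L}+(L+1)^2e^{-10s}\big)\le L^{-5}.$$
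Combining this with (9) and (13), and using $w\le\ell$, finishes the proof. ∎

### 3.2. Proof of Proposition 8

Let $T_L=T(0,0,L)$. Let $E_L$ be the event that $\eta^{A\cap T_L}_{L^4}$ fills $T_L$, and let $\pi(L)=\mathbb P(E_L)>0$. Call an event *increasing* if it is preserved by adding initial sites and removing errors. Each $E_L$ is increasing.

**Step 1: a recursion.** Let $\ell_0\le\ell\le L\le e^{\ell/4}$ and $1\le h\le\ell-\sqrt\ell$ be integers. We claim that every increasing event $E\subset E_L$ determined by time $L^4$ satisfies
$$\mathbb P(E\cap E_{L+h})\ge\mathbb P(E)\big(1-e^{-L\pi(\ell)/(4\ell)}\big)\big(1-3e^{-(\ell-h)}-L^{-5}\big).\tag{14}$$

Put $w=\ell-h$. Consider the triangles $T(b_1,b_2,L+h)$ with
$$b_1=-i(\ell+1),\qquad b_2=w-L-b_1,\qquad 0\le i\le\frac{L-w}{\ell+1}.$$
They have size $\ell$, lie in $T_{L+h}$, and meet $T_L$ in triangles of size $w$. They are pairwise disjoint, and there are at least $L/(2\ell)$ of them.

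In each, run the automaton from the part of $A$ inside it. It fills its triangle at time $\ell^4$ with probability $\pi(\ell)$. If $L>\ell$, then $L^4-\ell^4\in[\ell^3,e^\ell]$. So by Lemma 9 with $T=T'$, it fills its triangle at time $L^4$ with probability at least $\pi(\ell)/2$.

These events are independent and increasing. By Harris's inequality, at least one of them occurs together with $E$ with probability at least $\mathbb P(E)(1-e^{-L\pi(\ell)/(4\ell)})$. Now apply the Markov property at time $L^4$, and Lemma 9 with $t=(L+h)^4-L^4$. This proves (14).

**Step 2: the cost per unit size vanishes.** Let $\lambda(L)=-L^{-1}\log\pi(L)$. We show that $\lambda(L)\to0$. For large $L$, put
$$\ell=\lceil4\log L\rceil,\qquad h=\lfloor\ell-\sqrt\ell\rfloor,\qquad J=\Big\lceil\frac{L-\ell}{h}\Big\rceil,\qquad\beta=\min\{\pi(\ell),1/L\}.$$
Apply (14) $J$ times to pass from size $\ell$ to size $L$, in increments of $h$, except that the last increment may be smaller. The $j$-th application starts from a size of at least $j\ell/2$. It therefore contributes a factor of at least $(1-e^{-j\beta/8})/2\ge j\beta/32$. Hence
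$$\pi(L)\ge\beta\,J!\,(\beta/32)^J\ge\beta^{J+1}(J/100)^J.$$

We have $\log(1/\beta)\le\ell\max\{\lambda(\ell),1/4\}$, and also
$$J\ell/L=1+O(\ell^{-1/2}),\qquad\log(J/100)=\ell/4-O(\log\ell).$$
It follows that, for an absolute constant $C$,
$$\lambda(L)\le(1+C\ell^{-1/2})\big(\lambda(\ell)-\tfrac14\big)^++C\ell^{-1/2}.\tag{15}$$

In particular, $1+\lambda(L)\le(1+C\ell^{-1/2})(1+\lambda(\ell))$. The iterates of $L\mapsto\lceil4\log L\rceil$ decrease at least geometrically until they reach a bounded range, so $\lambda$ is bounded. By (15), $\bar\lambda=\limsup_L\lambda(L)$ satisfies $\bar\lambda\le(\bar\lambda-1/4)^+$. Thus $\bar\lambda=0$.

**Step 3: growth forever.** With $\ell=\lceil4\log L\rceil$, Step 2 gives $\pi(\ell)=L^{-o(1)}$. For $h=1$ and large $L$, the product of the last two factors in (14) is then at least $1-L^{-2}$. Hence
$$\mathbb P\Big(\bigcap_{L\ge L_0}E_L\Big)>0$$
for some $L_0$.

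By ergodicity, almost surely the translate of this event by $k(1,1,-2)$ occurs for some $k\ge0$. The translated triangle $T(k,k,L-2k)$ contains $0$ when $L\ge2k$. So almost surely, for all large $L$, the set $\eta^A_{L^4}$ fills a triangle of size $L$ containing $0$.

When this happens, Lemma 9 with $T=T'$ shows that, given the history up to time $L^4$, the event $0\in\eta_n^A$ has probability at least $1/2$ for each $n\in[(L+1)^4,(L+2)^4)$. This proves the bound on the lower limit. By Lévy's zero–one law, it also shows that almost surely the origin is occupied at arbitrarily late times. ∎

## 4. Proofs of Theorems 2 and 3

For a closed set $\mathcal S\subset S^1$, let $\mathcal U_R(\mathcal S)$ be the family of all nonempty sets $X\subset\{x\in\mathbb Z^2:0<|x|\le R\}$ that are contained in no $\mathbb H_u$ with $u\in\mathcal S$. We realise its Ising dynamics by the construction of §2.1 with $\delta=1$, occupied sites being minus spins. As in the comparison of threshold voter models with contact processes [7], we bound the minus set from below by letting every death mark succeed.

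We use the following theorem of Liggett, Schonmann and Stacey [12]. For every $k$ and $\varepsilon>0$ there is $\varepsilon'>0$ such that a $k$-dependent family of events indexed by $\mathbb Z^2$, each of probability at least $1-\varepsilon'$, dominates an independent family with probabilities $1-\varepsilon$.

### Proof of Theorem 2

First let $\mathcal S=\{(1,0),(0,1),(-1,-1)/\sqrt2\}$, and let $\mathcal U=\mathcal U_{9M}(\mathcal S)$ for a large integer $M$. In the coordinates of $\mathbb L$, a set $X$ of nonzero sites within range is a rule if and only if $\max_{x\in X}x_j\ge0$ for $j=1,2,3$.

**The stable set.** The three directions of $\mathcal S$ are stable by definition. Any direction corresponds to a functional $\sum_j\psi_jx_j$ on $\mathbb L$, with $\psi$ defined up to adding a constant. For a direction outside $\mathcal S$, the minimum of $\psi$ is attained at a unique index $j$. The functional is then negative on $V_j(0)$, which is a rule. So the stable set is exactly $\mathcal S$, and $\mathcal U$ is critical.

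**Comparison with the automaton.** For $z\in\mathbb L$, let $\Delta_z=3Mz+T(M,M,M)$. Let $S_j(z)$ be the set of the $3M-1$ non-corner points on the side of $\Delta_z$ where $x_j$ is maximal. Distinct triangles $\Delta_z$ share at most a corner, so these sets are pairwise disjoint.

Let $O_n$ be the set of $z$ such that each of $S_1(z),S_2(z),S_3(z)$ contains at least $M/2$ minus spins at time $n$. If $p<1$, then $O_0$ is a Bernoulli set of positive density.

Condition on the history up to time $n$, and let $z\in\Phi(O_n)$. For each $j$, we can choose $y^j\in O_n$ with $\|y^j-z\|\le1$ and $y_j^j\ge z_j$. Let $G_z$ be the event that, for each $j$, both of the following hold during $(n,n+1]$.

- Some site of $S_j(y^j)$ that is minus at time $n$ has no death mark.
- At least $M/2$ sites of $S_j(z)$ have a birth mark and no death mark.

On $G_z$, the first condition provides sites $x^1,x^2,x^3$ that are minus throughout the interval. For every $x\in\Delta_z$ they satisfy $x^j_j\ge x_j$ and $\|x^j-x\|\le6M$, hence $|x^j-x|\le9M$. So whenever $x$ is plus, the rule $\{x^1-x,x^2-x,x^3-x\}$ opposes it. Every birth mark in $\Delta_z$ therefore succeeds, and the second condition gives $z\in O_{n+1}$.

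A site has a birth mark and no death mark with probability $e^{-1}(1-e^{-1})>0.23$. So the conditional probability of $G_z$ tends to $1$ as $M\to\infty$, uniformly in the history. For $z\notin\Phi(O_n)$, let $G_z$ be the sure event. The range of dependence of $(G_z)$ does not depend on $M$.

By [12], we can fix $M$, independently of $p$, so that $O_{n+1}$ conditionally dominates the set obtained by deleting each point of $\Phi(O_n)$ independently with probability $\varepsilon$. Here $\varepsilon$ is the constant of Proposition 8. Since $\Phi$ is increasing, there is a coupling with $\eta_n^{O_0}\subset O_n$ for all $n$.

**Conclusion.** By Proposition 8, almost surely $0\in O_n$ infinitely often, and $\liminf_n\mathbb P(0\in O_n)\ge1/2$. If $0\in O_n$ and $M$ is large, the argument above shows that $\sigma_{n+1}(0)=-$ with conditional probability at least $1/5$. By the conditional Borel–Cantelli lemma, the origin is almost surely minus at arbitrarily late times.

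A minus spin persists for a further unit of time with probability at least $e^{-1}$, so
$$\liminf_{t\to\infty}\mathbb P(\sigma_t(0)=-)\ge\frac1{10e}>\frac1{30}.$$
By symmetry, if $p>0$ the origin is also almost surely plus at arbitrarily late times. By translation invariance, every spin flips infinitely often.

**Other triples.** For a general triple, choose integer vectors $n_1,n_2,n_3$ in its three directions with $n_1+n_2+n_3=0$. Let $K_0$ be the matrix with rows $n_1,n_2$, and let $K=|\det K_0|\,K_0^{-1}$, an integer matrix. Then $\langle Kx,n_j\rangle=|\det K_0|\,x_j$ for $j=1,2,3$. So the family $\{KX:X\in\mathcal U\}$ has the required stable set. Its dynamics consists of independent copies of the $\mathcal U$-Ising dynamics, one on each coset of $K\mathbb Z^2$. ∎

### Proof of Theorem 3

We use the following case of Toom's stability theorem [15]. Let $Y_1,Y_2\subset\mathbb Z^2$ be finite nonempty sets with disjoint convex hulls, and let
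$$\Psi(A)=\{z:z+Y_1\subset A\text{ or }z+Y_2\subset A\}.$$
Start from $\mathbb Z^2$, and at each step apply $\Psi$ and then delete each site independently with probability $\varepsilon$. If $\varepsilon$ is small, then at every time the origin is occupied with probability at least $1/2$.

Choose $v\notin\mathcal S$. For each $u\in\mathcal S$, some lattice point $y\in\mathbb H_v$ has $\langle y,u\rangle>2$. By compactness, a finite set $Y_1\subset\mathbb H_v$ contains such a point for every $u\in\mathcal S$. Put $Y_2=kY_1$, where the integer $k$ is large enough that the two convex hulls are disjoint.

Take $M$ large, and then $R$ large in terms of $M$. The family $\mathcal U_R(\mathcal S)$ contains a given family with stable set $\mathcal S$, so its stable set is $\mathcal S$.

Let $O_n$ be the set of $z$ for which the square $Mz+[0,M)^2$ contains at least $M$ minus spins at time $n$. For $p\le p_0$, the density of the Bernoulli set $O_0$ tends to $1$ as $M\to\infty$.

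Suppose that $z+Y_i\subset O_n$. With probability tending to $1$ as $M\to\infty$, each square indexed by $z+Y_i$ contains a minus site with no death mark in $(n,n+1]$. These sites form a rule opposing any plus site in the square of $z$, because for every $u\in\mathcal S$ one of them lies at least $2M-\sqrt2M>0$ further in direction $u$. With probability tending to $1$, at least $M$ sites of the square of $z$ also have a birth mark and no death mark, and then $z\in O_{n+1}$.

As before, [12] shows that $(O_n)$ dominates the noisy $\Psi$-automaton, with $O_0$ playing the role of its first step. Hence $\mathbb P(0\in O_n)\ge1/2$ for all $n$. So almost sure fixation at $+$ fails for every $p\le p_0$. ∎

## References

1. M. Aizenman and J. L. Lebowitz, Metastability effects in bootstrap percolation, *J. Phys. A* 21 (1988), 3801–3813. (The merging of blocks in §2.3 is a time-dependent version of their rectangles process and of the covering algorithm in [4].)
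2. P. Berman and J. Simon, Investigations of fault-tolerant networks of computers, *Proc. 20th ACM STOC* (1988), 66–77.
3. D. Blanquicett, Fixation for two-dimensional $\mathcal U$-Ising and $\mathcal U$-voter dynamics, *J. Stat. Phys.* 182 (2021). Numbering as in arXiv:2003.02420 (March 2020).
4. B. Bollobás, P. Smith and A. Uzzell, Monotone cellular automata in a random environment, *Combin. Probab. Comput.* 24 (2015), 687–722.
5. H.-N. Chen, On the stability of a population growth model with sexual reproduction on $\mathbb Z^2$, *Ann. Probab.* 20 (1992), 232–285.
6. H.-N. Chen, On the stability of a population growth model with sexual reproduction on $\mathbb Z^d$, $d\ge2$, *Ann. Probab.* 22 (1994), 1195–1226.
7. J. T. Cox and R. Durrett, Nonlinear voter models, in *Random Walks, Brownian Motion, and Interacting Particle Systems*, Birkhäuser, 1991.
8. M. Damron, L. Petrov and D. Sivakoff, Coarsening model on $\mathbb Z^d$ with biased zero-energy flips and an exponential large deviation bound for ASEP, *Comm. Math. Phys.* 362 (2018), 185–217.
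9. L. R. Fontes, R. H. Schonmann and V. Sidoravicius, Stretched exponential fixation in stochastic Ising models at zero temperature, *Comm. Math. Phys.* 228 (2002), 495–518.
10. P. Gács, A new version of Toom's proof, arXiv:2105.05968.
11. T. M. Liggett, *Interacting Particle Systems*, Springer, 1985.
12. T. M. Liggett, R. H. Schonmann and A. M. Stacey, Domination by product measures, *Ann. Probab.* 25 (1997), 71–95.
13. L. Marêché, Fixation for $\mathcal U$-Ising and $\mathcal U$-voter dynamics with frozen vertices, arXiv:2402.07807.
14. R. Morris, Bootstrap percolation, and other automata, *European J. Combin.* 66 (2017), 250–263.
15. A. L. Toom, Stable and attractive trajectories in multicomponent systems, in *Multicomponent Random Systems*, Dekker, 1980, 549–575.
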